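\documentclass[12pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\allowdisplaybreaks

\title[The sharp Sobolev inequality for vector fields]{The sharp constant and the optimizers\\ in a Sobolev inequality for vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the optimal constant and all optimizers in the inequality that bounds the $L^3$ norm of a vector field on $\R^3$, modulo gradients, by the $L^{3/2}$ norm of its curl. Up to gradients, constant factors and M\"obius transformations there is exactly one optimizer. It is azimuthal, and its profile solves an ordinary differential equation. This solves a problem of Frank and Loss and proves a conjecture of Mederski. The proof combines weighted Bochner identities with a Gagliardo--Nirenberg inequality on the sphere that improves under a center of mass condition.
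\end{abstract}

\maketitle

\section{Introduction and main result}

A magnetic field in three dimensions can support a zero mode of the Dirac operator only if it is sufficiently strong. In order to quantify this, Frank and Loss \cite{FL1,FL2} were led to two conformally invariant Sobolev inequalities, one for spinors and one for vector fields, and they asked for the optimal constants and the optimizers. The size needed for a zero mode is by now known, both in terms of the vector potential \cite{FL3} and in terms of the magnetic field \cite{WZ2}, and the spinor inequality has been settled by Seo \cite{Se}. The subject of this paper is the inequality for vector fields, which has remained open.

To state the problem, let $\mathcal Y$ be the space of all $A\in L^3(\R^3,\R^3)$ whose distributional curl $\nabla\wedge A$ lies in $L^{3/2}$, and let
\begin{equation}\label{eq:S}
S:=\inf_{A\in\mathcal Y,\ \nabla\wedge A\not\equiv0}\ \frac{\|\nabla\wedge A\|_{3/2}^{3/2}}{\inf_{\phi\in\dot W^{1,3}(\R^3)}\|A-\nabla\phi\|_3^{3/2}}\,.
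\end{equation}
The main theorem of \cite{FL2} is that this infimum is attained. It was conjectured there that a minimizer is given by the field of Loss and Yau \cite{LY}, which corresponds to a Hopf field on $\Sph^3$ and whose quotient is $4\pi$. Wang and Zhang \cite{WZ1} showed that this is not so, and Bieganowski and Mederski \cite{BM} found an explicit azimuthal field with a smaller quotient.

Mederski \cite{Me} then solved the problem within the class of azimuthal fields $A=r^{-1}\psi(r,x_3)\,e_\theta$, where $(r,\theta,x_3)$ are cylindrical coordinates. He observed that for these fields the infimum over $\phi$ is attained at $\phi=0$ and that, if the half-plane $\{r>0\}$ is viewed as the hyperbolic plane, the quotient in \eqref{eq:S} is $\sqrt{2\pi}$ times the one in
$$
\Lambda:=\inf_{0\not\equiv\psi\in C_c^\infty(\Hyp^2)}\frac{\int_{\Hyp^2}|\nabla\psi|^{3/2}}{\big(\int_{\Hyp^2}|\psi|^3\big)^{1/2}}\,.
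$$
Thus $S\le\sqrt{2\pi}\,\Lambda$, and he conjectured that equality holds. No closed formula for $\Lambda$ is known. The numerical value given in \cite{Me} is $\sqrt{2\pi}\,\Lambda\approx11.2615$.

We describe the candidate for the minimizer by a first order system. In Section \ref{sec:profile} we construct functions $U_1,U_2\in C^1([0,\frac\pi2])$, positive in the open interval, such that
\begin{equation}\label{eq:ode}
U_1'=\tan\tau\ U_1-U_2^2\,,\qquad U_2'=-\cot\tau\ U_2+U_1^2\,,\qquad U_2(\tau)=U_1(\tfrac\pi2-\tau)\,.
\end{equation}
We put
$$
A_*(x):=\frac{2}{1+|x|^2}\,U_1\Big(\arccos\frac{2r}{1+|x|^2}\Big)\,e_\theta\,,
\qquad
I_*:=4\pi^2\int_0^{\pi/2}U_1^3\sin\tau\cos\tau\,d\tau\,.
$$
M\"obius transformations $\Psi$ of $\R^3\cup\{\infty\}$ act on vector fields as they do on one-forms, that is, by $\Psi^*A:=(D\Psi)^TA\circ\Psi$. Our main result reads as follows.

\begin{theorem}\label{main}
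One has $S=\sqrt{2\pi}\,\Lambda=\sqrt{I_*}$. A field $A\in\mathcal Y$ is a minimizer for $S$ if and only if
$$
A=c\,\Psi^*A_*+\nabla\phi
$$
with $c\in\R\setminus\{0\}$, a M\"obius transformation $\Psi$ and $\phi\in\dot W^{1,3}(\R^3)$.
\end{theorem}

In its dual form, the theorem bounds the mutual helicity, or average linking number, of two magnetic fields.

\begin{corollary}\label{linking}
For all $A,A'\in\mathcal Y$,
$$
\Big|\int_{\R^3}A\cdot(\nabla\wedge A')\,dx\Big|\le(2\pi\Lambda^2)^{-1/3}\,\|\nabla\wedge A\|_{3/2}\,\|\nabla\wedge A'\|_{3/2}\,,
$$
and the constant is optimal.
\end{corollary}

This should be compared with the theorem of Wang and Zhang \cite{WZ2} that for $A'=A$ the optimal constant is the smaller number $(4\pi)^{-2/3}$, attained by the Hopf field.

We shall deduce Theorem \ref{main} from a result about \emph{all} solutions of the Euler--Lagrange equation. On the sphere this equation is equivalent to the system
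\begin{equation}\label{eq:system}
\nabla\wedge A_1=|A_2|A_2\,,\qquad\nabla\wedge A_2=|A_1|A_1\,.
\end{equation}
We write the points of $\Sph^3$ as $(\cos\tau\,e^{i\theta_1},\sin\tau\,e^{i\theta_2})$, denote by $e_i$ the unit vector in the direction of $\partial_{\theta_i}$, and orient $\Sph^3$ so that $e_2\wedge e_1=\partial_\tau$. Then \eqref{eq:ode} says that $(U_1e_1,U_2e_2)$ solves \eqref{eq:system}.

\begin{theorem}\label{leastenergy}
Let $A_1,A_2$ be vector fields in $L^3(\Sph^3)$, not both zero, that solve \eqref{eq:system} in the sense of distributions. Then
$$
\int_{\Sph^3}|A_1|^3=\int_{\Sph^3}|A_2|^3\ge I_*\,.
$$
Equality holds if and only if $(A_1,A_2)$ is the pull-back of $(U_1e_1,U_2e_2)$ by an orientation preserving conformal transformation of $\Sph^3$.
\end{theorem}

Let us discuss the proof and its relation to earlier work. The minimization over gauges stands in the way of rearrangement and reflection arguments, so we work with the system \eqref{eq:system}. As a model, consider the case $A_1=A_2=A$ on $\R^3$. Bochner's formula gives $4\int|\nabla|A||^2\le\int|A|^4$, and one of the Gagliardo--Nirenberg inequalities of Del Pino and Dolbeault \cite{DD} turns this into the optimal lower bound on $\|A\|_3$. This case is that of \cite{WZ2}, and its connection with \cite{DD} is known; see the introduction of \cite{GN}. The argument is sharp because the Hopf field has constant length on $\Sph^3$, which is not true of our optimizer.

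We therefore define two functions $\rho$ and $\tau$ on $\Sph^3$ by $|A_i|=\rho\,U_i(\tau)$, so that $\rho\equiv1$ for the expected optimizer. A weighted Bochner identity gives information about the volume $\int\rho^3$, and a second, first order identity compares the volume with $\int|A_i|^3$. This scheme appears in Seo's work on the Dirac operator \cite{Se}, which is the closest precedent of our method. There the optimizer is explicit, and the Lichnerowicz formula produces the scalar curvature, to which the Sobolev inequality applies. For vector fields one only sees the Ricci curvature in the directions of $A_1$ and $A_2$, and the optimizer is not explicit.

Three ingredients make up for this. First, we choose weights, defined by quadratures from $U_1$ and $U_2$, for which all terms of first order in the deviation from the optimizer cancel. An additional identity takes care of the angle between $A_1$ and $A_2$ (Section \ref{sec:ineq}). Second, we enclose the profile between polynomial barriers, which determines the signs of the remaining terms (Sections \ref{sec:profile} and \ref{sec:weights}). The outcome is an inequality for $\rho$ in which a fixed fraction of the gradient term has been lost. Third, we use the conformal group to put the center of mass of $\rho^3$ at the origin and show that the Gagliardo--Nirenberg inequality then improves by more than this fraction (Section \ref{sec:gn}). That such a condition improves Sobolev inequalities goes back to Aubin \cite{Au}. We need a version with explicit constants that is an equality for constant functions.

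The losses multiply only terms that vanish for the optimizer, and this is why rough numerical bounds lead to a sharp result. All decimals in the proofs are exact rational numbers, and every estimate can be checked by hand. Conformal invariance is essential to the argument, and we do not address the corresponding question for $\|\nabla\wedge A\|_2$ raised in \cite{MS}.

\section{Some preliminary results}

Vector fields will be identified with one-forms. In three dimensions the integral $\int|A|^3$ and the system \eqref{eq:system} are invariant under orientation preserving conformal maps, and a change of orientation is compensated by replacing $A_2$ with $-A_2$. Moreover, a point is a removable singularity for $L^3$ solutions, since it can be cut out by functions whose gradients are arbitrarily small in $L^{3/2}$. Hence the stereographic projection $x\mapsto(2x,1-|x|^2)/(1+|x|^2)$ identifies the $L^3$ solutions on $\Sph^3$ with those on $\R^3$. The pull-back of $U_1e_1$ is $A_*$.

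We shall use the following facts from \cite[Theorem 1.1 and Lemmas 2.3 and 7.2]{FL2}. Each class $A+\nabla\dot W^{1,3}$ contains exactly one field with $\nabla\cdot(|A|A)=0$, and this field minimizes the $L^3$ norm in its class. The infimum $S$ is attained. A minimizer in this gauge with $\|A\|_3=1$ satisfies
\begin{equation}\label{eq:el}
\nabla\wedge\big(|\nabla\wedge A|^{-1/2}\,\nabla\wedge A\big)=S|A|A\,.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{linking} given Theorem \ref{leastenergy}]
A nontrivial solution of \eqref{eq:system} on $\R^3$ satisfies $\nabla\cdot(|A_1|A_1)=0$ and $\int|\nabla\wedge A_1|^{3/2}=\int|A_2|^3=\int|A_1|^3$. So the quotient of $A_1$ in \eqref{eq:S} is $(\int|A_1|^3)^{1/2}$. In particular, all fields $c\,\Psi^*A_*+\nabla\phi$ have quotient $\sqrt{I_*}$, and $S\le\sqrt{I_*}$.

If $A$ is a minimizer normalized as in \eqref{eq:el}, then $A_1:=S^{2/3}A$ and $A_2:=|\nabla\wedge A_1|^{-1/2}\nabla\wedge A_1$ solve \eqref{eq:system}, and $\int|A_1|^3=S^2\le I_*$. By Theorem \ref{leastenergy}, $S^2=I_*$ and $A_1=\Psi^*A_*$ for some $\Psi$. The field $A_*$ is azimuthal, and the corresponding function $\psi=\cos\tau\,U_1$ tends to zero at infinity in $\Hyp^2$. The trial functions $(\psi-\epsilon)_+$ show that $\sqrt{2\pi}\,\Lambda\le S$. The opposite inequality was noted in the introduction.

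The left side in the corollary does not change if a gradient is added to $A$. So the inequality follows from H\"older's inequality and the theorem, and it is an equality for $(A,A')=(A_1,A_2)$.
\end{proof}

The system \eqref{eq:system} degenerates where the fields vanish. The next lemma provides all the regularity that we need. Its last step is a Cordes-type argument, as used for $p$-harmonic functions in \cite{MW}. Regularity in the case $A_1=A_2$ is discussed in \cite{WZ2}.

\begin{lemma}\label{regularity}
If $A_1,A_2\in L^3(\Sph^3)$ solve \eqref{eq:system}, then $A_1,A_2\in H^1(\Sph^3)$.
\end{lemma}

\begin{proof}
We first work on $\R^3$ and recall that for $X,Y\in\R^3$,
\begin{equation}\label{eq:mono}
\begin{split}
(|X|X-|Y|Y)\cdot(X-Y)&\ge\tfrac12(|X|+|Y|)|X-Y|^2\,,\\
\big||X|X-|Y|Y\big|&\le(|X|+|Y|)|X-Y|\,.
\end{split}
\end{equation}
Let $e(R):=\int_{B_R}(|A_1|^3+|A_2|^3)$, where $B_R$ is a ball with arbitrary center, so small that $e(R)\le1$. By the Sobolev--Poincar\'e inequality for forms \cite{IL}, we have $A_1=F+\nabla\phi$ in $B_R$ with $\|F\|_{L^3(B_R)}\lesssim\|\nabla\wedge A_1\|_{L^{3/2}(B_R)}\le e(R)^{2/3}$. Let $v$ be the $3$-harmonic function in $B_R$ with the boundary values of $\phi$. Then $\int_{B_R}|\nabla v|^3\lesssim e(R)$, and $\sup_{B_{R/2}}|\nabla v|^3\lesssim R^{-3}e(R)$ by the interior gradient bound \cite{Uh}. Since $|A_1|A_1$ and $|\nabla v|\nabla v$ are divergence free,
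$$
\tfrac12\int_{B_R}|A_1-\nabla v|^3\le\int_{B_R}(|A_1|A_1-|\nabla v|\nabla v)\cdot F\lesssim e(R)^{4/3}\,.
$$
Arguing in the same way for $A_2$, we find $e(r)\lesssim\big((r/R)^3+e(R)^{1/3}\big)e(R)$ for $r\le R/2$. As $e(R)\to0$ for $R\to0$ uniformly in the center, iteration gives $e(r)\lesssim r^2$, and therefore $\int_{B_r}|\nabla\wedge A_i|\lesssim r^{7/3}$, uniformly in the center.

Let $A$ be $A_1$ or $A_2$ and write $A=\tilde A+\nabla\phi$, where $\tilde A$ is the Biot--Savart integral of $\nabla\wedge A$ and has its derivatives in $L^{3/2}$ \cite[Lemma 2.1]{FL2}. The bound just proved shows that $\tilde A$ is bounded. Denoting translation by $a\in\R^3$ by a superscript, we infer that $\|\tilde A^a-\tilde A\|_3\lesssim|a|^{1/2}$. Since $|A^a|A^a-|A|A$ is divergence free, its integrals against $A^a-A$ and against $\tilde A^a-\tilde A$ agree. By \eqref{eq:mono} and the Schwarz inequality,
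$$
\int|A^a-A|^3\le\int(|A^a|+|A|)|A^a-A|^2\le4\int(|A^a|+|A|)|\tilde A^a-\tilde A|^2\lesssim|a|\,.
$$
Thus $A\in W^{1/4,3}(\R^3)\subset L^4(\R^3)$. Using two stereographic projections we obtain $A_i\in L^4(\Sph^3)$, and so $\nabla\wedge A_i\in L^2(\Sph^3)$.

We return to the sphere. The divergence free part of $A$ is now in $H^1$, and we approximate it in $H^1$ by smooth fields. Let $F_k$ minimize $\int(k^{-2}+|F|^2)^{3/2}$ among all fields that differ from the $k$-th approximation by a gradient. This is a nondegenerate scalar problem, so $F_k$ is smooth \cite{LU}. Its Euler--Lagrange equation reads $\nabla\cdot F_k=-\vartheta\,n\cdot\nabla_nF_k$, where $n$ is the direction of $F_k$ and $\vartheta=|F_k|^2/(k^{-2}+|F_k|^2)$. The trace of $\nabla F_k$ on $n^\perp$ is therefore $-(1+\vartheta)\,n\cdot\nabla_nF_k$, and
$$
|\nabla F_k|^2\ge\big(1+\tfrac12(1+\vartheta)^2\big)(n\cdot\nabla_nF_k)^2\ge3(\nabla\cdot F_k)^2\,.
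$$
Since $\int(|\nabla F_k|^2+2|F_k|^2)=\int(|\nabla\wedge F_k|^2+(\nabla\cdot F_k)^2)$, the sequence $(F_k)$ is bounded in $H^1$. A subsequence converges in $L^3$ to some $F\in H^1$ that differs from $A$ by a gradient and satisfies $\nabla\cdot(|F|F)=0$. By \eqref{eq:mono}, $F=A$.
\end{proof}

\section{Construction of the profile}\label{sec:profile}

In this section we solve \eqref{eq:ode} in a way that yields quantitative information. We use the variables
$$
h:=\cos2\tau\in[-1,1]\,,\qquad s:=\sin2\tau=\sqrt{1-h^2}\,,\qquad t:=h^2\,.
$$
A prime denotes $d/d\tau$ and a dot denotes $d/dh$, so $f'=-2s\dot f$. Note that $s\tan\tau=1-h$ and $s\cot\tau=1+h$. With a positive solution of \eqref{eq:ode} we associate
$$
a_1:=\frac{U_2^2}{U_1}\,,\qquad a_2:=\frac{U_1^2}{U_2}\,,\qquad b_i:=\frac s2\,a_i\,,\qquad b:=b_1+b_2\,,\qquad\delta:=b_2-b_1
$$
and
$$
W_1:=U_1'/U_1=\tan\tau-a_1\,,\qquad W_2:=U_2'/U_2=a_2-\cot\tau\,.
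$$

\begin{proposition}\label{profile}
There is a smooth positive solution of \eqref{eq:ode} on $(0,\frac\pi2)$ for which
\begin{equation}\label{eq:DE}
b=2-s^2E\,,\qquad\delta=2h+hs^2D\,,
\end{equation}
where $D$ and $E$ are even functions of $h$ with
\begin{equation}\label{eq:box}
0.6\le D\le\tfrac23+\tfrac5{24}t^3\le\tfrac78\,,\qquad0.08\le E\le0.09+0.035\,t\,.
\end{equation}
\end{proposition}

\begin{proof}
Since $U_1^3=a_1a_2^2$ and $U_2^3=a_1^2a_2$, the differential equations in \eqref{eq:ode} are equivalent, for positive functions, to
\begin{equation}\label{eq:bi}
s^2\dot b_1=b_1\big(\tfrac{3-h}2-b_1-2b_2\big)\,,\qquad s^2\dot b_2=b_2\big(2b_1+b_2-\tfrac{3+h}2\big)\,,
\end{equation}
that is, to
\begin{equation}\label{eq:bdelta}
s^2\dot b=(b-\tfrac32)\delta-\tfrac12hb\,,\qquad s^2\dot\delta=\tfrac32b(b-1)-\tfrac12\delta(\delta+h)\,.
\end{equation}
For $0<h<1$ we insert \eqref{eq:DE} and obtain
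\begin{align*}
2(1-t)\,\partial_tE&=\tfrac72E-\tfrac12D+(1-t)ED\,,\\
2t(1-t)\,\partial_tD&=1-\tfrac92E-(1-\tfrac t2)D+(1-t)\big(\tfrac32E^2-\tfrac t2D^2\big)\,.
\end{align*}
We replace $E$ by the unknown $q$ defined by $9E=\frac14+(1-t)q+tD$. With $\mathcal L_1:=2t(1-t)\partial_t$ and $\mathcal L_2:=-2(1-t)\partial_t$, the system becomes
\begin{equation}\label{eq:Dq}
\mathcal L_1D=F_1:=\tfrac78-D-(1-t)H_1\,,\qquad\mathcal L_2q=F_2:=H_2-6q\,,
\end{equation}
where
$$
H_1:=\tfrac12q-\tfrac32E^2+\tfrac t2D^2\,,\qquad H_2:=\tfrac{21}4D-(1-t)qD-\tfrac32tD^2+\tfrac32E^2\,.
$$
We look for a solution in the region $D_-\le D\le D_+$, $q_-\le q\le q_+$, with
$$
D_-:=0.61\,,\quad D_+:=\tfrac23+\tfrac5{24}t^3\,,\quad q_-:=0.47-0.03\,t\,,\quad q_+:=0.55+0.04\,t\,.
$$
In this region $0.72\le9E\le0.8+0.325\,t$, so \eqref{eq:box} holds. Moreover, $F_1$ is nonincreasing in $q$ and $F_2$ is increasing in $D$. We claim that
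\begin{equation}\label{eq:barrier}
\begin{aligned}
\mathcal L_1D_+&\ge F_1(D_+,q_-)\,,&\qquad\mathcal L_1D_-&\le F_1(D_-,q_+)\,,\\
\mathcal L_2q_+&\ge F_2(D_+,q_+)\,,&\mathcal L_2q_-&\le F_2(D_-,q_-)\,.
\end{aligned}
\end{equation}
In this order, these inequalities follow from
\begin{align*}
H_1(D_+,q_-)&\ge0.22+0.19\,t\ge\tfrac5{24}(1+t+t^2)-\tfrac54t^3\,,\\
(1-t)H_1(D_-,q_+)&\le(1-t)(0.265+0.21\,t)\le0.265\,,\\
H_2(D_+,q_+)&\le3.16+0.38\,t\le3.22+0.32\,t\,,\\
H_2(D_-,q_-)&\ge2.915-0.272\,t\ge2.88-0.24\,t\,.
\end{align*}
In the first line we used $\frac32E^2\le0.0122+0.0113\,t$ and $0.01-0.02\,t-0.21\,t^2+1.25\,t^3\ge0$; for the latter, distinguish $t\le\frac14$ and $t\ge\frac14$. In the second line we used that $9E\ge0.8$ when $q=q_+$. In the third line we used $q_+D_+\ge\frac{11}{30}$, $D_+^2\ge\frac49+\frac5{18}t^3$, $E\le\frac18$ and $t^2(\frac{21}4-2t)\le\frac{13}4$.

Choose $L>0$ so large that, in our region, $F_1+LD$ increases with $D$ and $F_2+Lq$ increases with $q$. We have $\mathcal L_j=d/d\zeta$, with $\zeta=\frac12\ln\frac t{1-t}$ for $j=1$ and $\zeta=\frac12\ln(1-t)$ for $j=2$. So for bounded continuous $f$ the equation $(\mathcal L_j+L)g=f$ has the unique bounded solution $g(\zeta)=\int_{-\infty}^\zeta e^{-L(\zeta-\zeta')}f(\zeta')\,d\zeta'$. By \eqref{eq:barrier}, the map
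$$
(D,q)\mapsto\big((\mathcal L_1+L)^{-1}(F_1+LD),\ (\mathcal L_2+L)^{-1}(F_2+Lq)\big)
$$
preserves the closed convex set of continuous pairs on $(0,1)$ that lie in our region. With respect to locally uniform convergence it is continuous and has relatively compact range. The Schauder--Tychonoff theorem gives a solution of \eqref{eq:Dq}.

The resulting $b$ and $\delta$ solve \eqref{eq:bdelta} for $0<h<1$. This system is regular at $h=0$, and $\delta\to0$ there. Thus the even extension of $b$ and the odd extension of $\delta$ solve it on $(-1,1)$. The functions $b_{1,2}=(b\mp\delta)/2$ are positive at $h=0$ and hence, by \eqref{eq:bi}, everywhere. The symmetry in \eqref{eq:ode} follows from $b_1(h)=b_2(-h)$.
\end{proof}

From now on $(U_1,U_2)$ is this solution. We set
$$
Z:=\frac{2\kappa\,U_1U_2}{s}\,,\qquad\mu:=\kappa\,(U_1^3+U_2^3)\,,
$$
where the constant $\kappa>0$ is such that $Z=1$ at $h=0$. Then $\kappa U_1^3=Zb_2$, $\kappa U_2^3=Zb_1$ and $\mu=Zb$. From \eqref{eq:ode}, \eqref{eq:DE} and \eqref{eq:bdelta} we get
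\begin{equation}\label{eq:Zmu}
\dot Z=-hDZ\,,\qquad\dot\mu=-\tfrac32hZ(D+E)\,.
\end{equation}
In particular, $Z$ is positive and Lipschitz on $[-1,1]$. As $\tau\to0$ we have $b_2\to2$, so both $U_1$ and $U_2/\sin\tau=Z\cos\tau/(\kappa U_1)$ have positive limits. By \eqref{eq:ode} and symmetry, $U_i\in C^1([0,\frac\pi2])$, and $U_1/\cos\tau$ and $U_2/\sin\tau$ are positive Lipschitz functions on $[0,\frac\pi2]$. Hence $(U_1e_1,U_2e_2)$ is a Lipschitz solution of \eqref{eq:system} on all of $\Sph^3$, and $\int_{\Sph^3}U_i^3=I_*$.

Finally, $\kappa(U_1U_2'-U_2U_1')=Z(b-1)>0$. Therefore $(\rho,\tau)\mapsto\rho\,(U_1(\tau),U_2(\tau))$ is a $C^1$ diffeomorphism from $(0,\infty)\times[0,\frac\pi2]$ onto $[0,\infty)^2\setminus\{0\}$.

\section{An integral inequality for solutions}\label{sec:ineq}

Throughout this section $(A_1,A_2)$ is a nontrivial $L^3$ solution of \eqref{eq:system} on $\Sph^3$, and $u_i:=|A_i|$. We define $\rho\ge0$ and, where $\rho>0$, $\tau\in[0,\frac\pi2]$ by
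$$
u_1=\rho\,U_1(\tau)\,,\qquad u_2=\rho\,U_2(\tau)\,.
$$
In this way every function of $\tau$ or $h$ becomes a function on $\{\rho>0\}$. We write $\av{\,\cdot\,}$ for the mean over $\Sph^3$, and $\bar F:=\frac12\int_{-1}^1F\,dh$ for a function $F$ of $h$. For the solution $(U_1e_1,U_2e_2)$ these two means agree.

By Lemma \ref{regularity}, $\nabla A_1=0$ almost everywhere on $\{u_1=0\}$. Thus $u_2=0$ almost everywhere on this set, and conversely. So $\Omega:=\{u_1u_2>0\}$ coincides with $\{\rho>0\}$ up to a null set. All integrands below are understood to vanish outside $\Omega$. We have $\rho\in H^1$ and $|\nabla\rho|+\rho|\nabla\tau|\lesssim|\nabla A_1|+|\nabla A_2|$. On $\Omega$ we put
$$
n_i:=A_i/u_i\,,\qquad\gamma:=n_1\cdot n_2\,,\qquad\nu:=n_2\wedge n_1\,,\qquad\xi:=\rho\nabla\tau-\rho^2\nu\,,
$$
and we denote by $\Sigma_i$ the trace-free symmetric part of the restriction of $\nabla n_i$ to the plane $n_i^\perp$, extended by zero in the direction $n_i$. The quantities $\gamma$, $\xi$ and $\Sigma_i$ vanish for $(U_1e_1,U_2e_2)$.

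Our weights are
\begin{equation}\label{eq:weights}
y:=\int_0^hZE\,,\quad w_1:=\frac14\int_{-1}^h(Z+y)\,,\quad w_2:=\frac14\int_h^1(Z-y)\,,\quad\Phi:=2(w_1+w_2)\,.
\end{equation}
Note that $y$ is odd, $w_1(h)=w_2(-h)$ and $\dot\Phi=y$. We shall see that $w_1,w_2>0$ on $(-1,1)$. We also set
$$
m:=\av{\rho^3}^{1/3}\,,\qquad\epsilon:=\av{(\mu/\bar\mu-1)\rho^3}\,,
$$
so that
\begin{equation}\label{eq:energy}
\int_{\Sph^3}(u_1^3+u_2^3)=2I_*\,(m^3+\epsilon)\,.
\end{equation}
The purpose of this section is to prove the following inequality.

\begin{proposition}\label{key}
Let
$$
\mathcal R:=\bar\Phi^{-1}\av{0.06\,Z|\xi|^2+0.007\,s^2Z\gamma^2\rho^4+0.1\,\rho^2\big(w_1|\Sigma_1|^2+w_2|\Sigma_2|^2\big)}.
$$
Then
\begin{equation}\label{eq:key}
0.9\av{|\nabla\rho|^2}+\mathcal R\le\av{\rho^4-\rho^2}+0.06\av{\rho^2(\rho-1)^2}+\tfrac23\,\epsilon\,.
\end{equation}
Moreover, $m^2\mathcal R\ge0.35\,\epsilon^2$, and $m^2\mathcal R\ge3\,\epsilon^2$ if $\epsilon\le0$.
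\end{proposition}

\subsection{The coefficients}

We first list the functions of $h$ that occur in the proof. Let
\begin{align*}
\beta_i&:=w_i'-2w_iW_i\,,&M&:=\sum_i(w_i'+2w_iW_i)\,,\\
N&:=\sum_iw_i'W_i\,,&G&:=N-\frac12\sum_ia_i^2w_i\,,
\end{align*}
and, for vectors $p,\xi$ and unit vectors $n_1,n_2$,
$$
\mathcal Q(p,\xi):=M\,p\cdot\xi+N|\xi|^2+\sum_i\beta_i\,(n_i\cdot\xi)\,\big(n_i\cdot(p+W_i\xi)\big)\,.
$$
For an even Lipschitz function $F$ of $h$ with $\bar F=0$ we put
$$
\psi_F:=s^{-2}\int_h^1F\,,\qquad F^\sharp:=F-\delta\,\psi_F\,.
$$
The function $\psi_F$ is odd and Lipschitz. We abbreviate $\mu^\sharp:=(\mu-\bar\mu)^\sharp$ and set
$$
Q:=-2(\Phi-\bar\Phi)-\tfrac13(\mu-\bar\mu)\,,\qquad z:=0.054\,(h-h^3)+0.013\,(h-h^9)\,.
$$
The next lemma concerns only the profile. Its proof is postponed to Section \ref{sec:weights}.

\begin{lemma}\label{bounds}
The following hold for $-1<h<1$.
\begin{enumerate}
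\item[(a)] $\frac23\le Z\le1$, $\ \bar\Phi\ge0.855$, $\ \Phi\ge\bar\Phi-\frac1{60}$, $\ \bar\mu/1.29\le\mu\le1.12\,\bar\mu$, and $w_{1,2}\ge0.14\,(1\pm h)Z$. The functions $w_i/U_i^2$ are Lipschitz in $\tau$.
\item[(b)] $\mu^\sharp\ge0$, $\ (\mu^\sharp)^2\le0.067\,s^2Z$ and $(Q^\sharp)^2\le0.003\,s^2Z$.
\item[(c)] $\mathcal Q(p,\xi)\ge0.147\,Z|\xi|^2-0.064\,|p|^2$ for all $p,\xi,n_1,n_2$.
\item[(d)] $G\ge s^2Z\,(0.04+\dot z)$, $\ \delta z\ge-s^2\dot z$, $\ s|\dot z|\le0.072$ and $|z|\le\min\{0.03,\,0.053\,s\}$.
\end{enumerate}
\end{lemma}

We also need two exact relations. By \eqref{eq:DE} and \eqref{eq:weights},
\begin{equation}\label{eq:F0}
F_0:=\mu-2Z+2hy=-\frac d{dh}(s^2y)\,,
\end{equation}
so $\bar F_0=0$ and $\psi_{F_0}=y$. Integration by parts gives $\bar\Phi=\Phi(1)-\overline{hy}=\bar Z-\overline{hy}$, and hence $\bar\mu=2\bar\Phi$. By \eqref{eq:Zmu}, the function $\Phi+Z-hy-\frac23\mu$ is constant, and we find its value by taking the mean. Thus
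\begin{equation}\label{eq:conserved}
\bar\mu=2\bar\Phi\,,\qquad Z-hy=\tfrac23(\mu+\bar\Phi)-\Phi\,.
\end{equation}

\subsection{First order identities}

We write $p:=\nabla\rho$ and
$$
\mathcal E:=\rho\,\nu\cdot\nabla\tau-\rho^2=\nu\cdot\xi-\gamma^2\rho^2\,.
$$
Since $|\nu|^2+\gamma^2=1$, we have
\begin{equation}\label{eq:E}
\mathcal E\le|\xi|\,,\qquad\mathcal E^2\le|\xi|^2+\gamma^2\rho^4\,.
\end{equation}

\begin{lemma}\label{firstorder}
One has $\av{u_1^3}=\av{u_2^3}$. For every even Lipschitz function $F$ with $\bar F=0$,
\begin{align}
\av{F\rho^3+F^\sharp\rho\,\mathcal E}&=0\,,\label{eq:id3}\\
\av{F\rho^4+F^\sharp\rho^2\mathcal E+\tfrac s2\psi_F\,\rho^2\,\nu\cdot p}&=0\,.\label{eq:id4}
\end{align}
Moreover, $\av{\mathcal Z}=0$, where
\begin{align*}
\mathcal Z&:=Z\gamma^2\rho^4\big(\gamma^2\delta z-|\nu|^2s^2\dot z\big)-s^2Z\dot z\,\gamma^2\rho^2\,\nu\cdot\xi+\tfrac s2Zz\,\gamma^2\rho^2\,\nu\cdot p\\
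&\qquad+sZz\,\gamma\rho^3\big(\Sigma_1(\nu,n_2)+\Sigma_2(\nu,n_1)\big)\,.
\end{align*}
\end{lemma}

\begin{proof}
The field $J:=\kappa A_2\wedge A_1=\frac s2Z\rho^2\nu$ is in $L^3$ and satisfies
$$
\nabla\cdot J=\kappa(u_1^3-u_2^3)=Z\delta\rho^3\in L^2\,.
$$
We may test this equation with any function in $H^1$. The constant function gives the first assertion. By \eqref{eq:Zmu} and \eqref{eq:DE},
$$
\tfrac s2Z\,(\psi_F/Z)'=-s^2(\dot\psi_F+hD\psi_F)=F^\sharp\,.
$$
So the test function $\rho\,\psi_F/Z$ gives \eqref{eq:id4}, and the test functions $\min\{k\rho,1\}\,\psi_F/Z$ give \eqref{eq:id3} as $k\to\infty$.

For the last identity we use $\rho\gamma^2z$, which is a Lipschitz function of $(A_1,A_2)$ because $\rho|z|\lesssim\min\{u_1,u_2\}$. By \eqref{eq:system}, the antisymmetric part of $(X,Y)\mapsto Y\cdot\nabla_Xn_i$ on $n_i^\perp$ is $\frac12\rho a_i\gamma\,n_i\cdot(X\wedge Y)$. Since $\nu$ is orthogonal to $n_1$ and $n_2$, it follows that
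$$
\nu\cdot\nabla\gamma=\Sigma_1(\nu,n_2)+\Sigma_2(\nu,n_1)-\tfrac12\rho\gamma\,(a_2-a_1)|\nu|^2\,.
$$
Together with $\frac s2(a_2-a_1)=\delta$ this gives $\nabla\cdot(\rho\gamma^2zJ)=\mathcal Z$.
\end{proof}

\subsection{The weighted Bochner identity}

\begin{lemma}\label{bochner}
One has
\begin{align*}
\bar\Phi\Big(\av{\rho^4-\rho^2}+\tfrac23\epsilon\Big)
&=\Big\langle\Phi|p|^2+\mathcal Q(p,\xi)+G\gamma^2\rho^4+\rho^2\sum_iw_i|\Sigma_i|^2\Big\rangle\\
&\qquad+\av{(\Phi-\bar\Phi)\rho^2(\rho-1)^2-Q^\sharp\rho(\rho-1)\,\mathcal E}.
\end{align*}
\end{lemma}

\begin{proof}
For a field $A\in H^1(\Sph^3)$ let $V:=\nabla_AA-(\nabla\cdot A)A$. Since the Ricci curvature of $\Sph^3$ equals $2$, we have in the sense of distributions
\begin{equation}\label{eq:bochner}
\nabla\cdot V=\operatorname{tr}\big((\nabla A)^2\big)-(\nabla\cdot A)^2+2|A|^2\,.
\end{equation}
We evaluate this for $A=A_1$ on $\Omega$. We have $n_1\cdot\nabla_XA_1=X\cdot\nabla u_1$, and \eqref{eq:system} gives
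\begin{equation}\label{eq:frame}
\nabla_{n_1}A_1=\nabla u_1+u_2^2\,\nu\,,\qquad\nabla\cdot A_1=-n_1\cdot\nabla u_1\,.
\end{equation}
So the restriction of $\nabla A_1$ to $n_1^\perp$ has trace $-2n_1\cdot\nabla u_1$ and trace-free symmetric part $u_1\Sigma_1$, and its antisymmetric part has the entries $\pm\frac12u_2^2\gamma$. Consequently,
$$
\operatorname{tr}\big((\nabla A_1)^2\big)-(\nabla\cdot A_1)^2=2|\nabla u_1|^2+2u_2^2\,\nu\cdot\nabla u_1+u_1^2|\Sigma_1|^2-\tfrac12\gamma^2u_2^4\,.
$$
The same holds for $A_2$, with the indices exchanged and $\nu$ replaced by $-\nu$. Put $\alpha_1:=a_1$, $\alpha_2:=-a_2$, $T:=\rho\nabla\tau$ and $Y_i:=U_i^{-1}\nabla u_i=p+W_iT$. Then the fields $V_i$ corresponding to $A_i$ satisfy
\begin{align*}
V_i&=\rho\,U_i^2\big(Y_i+(n_i\cdot Y_i)n_i+\alpha_i\rho^2\nu\big)\,,\\
\nabla\cdot V_i&=U_i^2\big(2|Y_i|^2+2\alpha_i\rho^2\,\nu\cdot Y_i+\rho^2|\Sigma_i|^2-\tfrac12a_i^2\gamma^2\rho^4+2\rho^2\big)\,.
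\end{align*}

We test with $w_i/U_i^2$, whose $\tau$-derivative is $\beta_i/U_i^2$. To justify this, let $\chi:=\min\{k\rho,1\}\,w_i/U_i^2$. Then $\chi\in H^1\cap L^\infty$ and $\rho\nabla\chi\in L^2$. We may test \eqref{eq:bochner} for the bounded field $\min\{1,l/u_i\}A_i$ with $\chi$, and we let $l\to\infty$ by dominated convergence. As $k\to\infty$, the term in which the cut-off is differentiated tends to zero, since it is bounded by a constant times the integral of $|\nabla A_1|^2+|\nabla A_2|^2$ over $\{0<\rho<1/k\}$.

We add the identities for $i=1,2$ and insert
$$
T=\xi+\rho^2\nu\,,\qquad\nu\cdot T=\mathcal E+\rho^2\,,\qquad|T|^2=|\xi|^2+\gamma^2\rho^4+2\rho^2\mathcal E+\rho^4\,.
$$
If $\mathcal I$ denotes the first mean on the right side in the lemma, the result is
\begin{equation}\label{eq:raw}
0=\mathcal I+\av{\Phi\rho^2+(N+N_1)\rho^4+(2N+N_1)\rho^2\mathcal E+\Pi\,\rho^2\,\nu\cdot p},
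\end{equation}
where $N_1:=\sum_i\alpha_iw_i'$ and $\Pi:=M+2\sum_i\alpha_iw_i$. Since $w_1'=-\frac s2(Z+y)$, $w_2'=\frac s2(Z-y)$, $W_1+\alpha_1=\tan\tau$ and $W_2+\alpha_2=-\cot\tau$, we find
\begin{equation}\label{eq:N}
N_1=\delta y-\mu\,,\qquad N+N_1=hy-Z\,,\qquad2N+N_1=F_0^\sharp
\end{equation}
and
$$
2s\Pi=4(1-h)w_1-4(1+h)w_2-2s^2y\,.
$$
The last expression vanishes at $h=1$. By \eqref{eq:F0} and \eqref{eq:conserved} its $h$-derivative is $2(Z-hy)-2\Phi+2F_0=-(F_0+Q)$. Hence $\Pi=\frac s2\psi_{F_0+Q}$.

We now subtract \eqref{eq:id4} with $F=F_0+Q$ from \eqref{eq:raw} and add \eqref{eq:id3} with $F=Q$. Since $hy-Z-F_0-Q=\Phi-2\bar\Phi$ by \eqref{eq:conserved}, we obtain
$$
0=\mathcal I+\av{\Phi\rho^2+Q\rho^3+(\Phi-2\bar\Phi)\rho^4-Q^\sharp\rho(\rho-1)\mathcal E}.
$$
The first three terms in the mean add up to
$$
\bar\Phi(\rho^2-\rho^4)+(\Phi-\bar\Phi)\rho^2(\rho-1)^2-\tfrac13(\mu-\bar\mu)\rho^3\,,
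$$
and the lemma follows because $\bar\mu=2\bar\Phi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key} given Lemma \ref{bounds}]
We add $\av{\mathcal Z}=0$ to the right side in Lemma \ref{bochner} and estimate pointwise. Let $\Gamma:=s^2Z\gamma^2\rho^4$. By (d), the sum of $G\gamma^2\rho^4$ and the first term of $\mathcal Z$ is at least $0.04\,\Gamma$. For the other terms of $\mathcal Z$ we use (a), (d) and $|\Sigma_i(\nu,n_j)|\le|\nu|^2|\Sigma_i|/\sqrt2$ to get
\begin{align*}
\big|s^2Z\dot z\,\gamma^2\rho^2\,\nu\cdot\xi\big|&\le0.065\,Z|\xi|^2+0.02\,\gamma^2|\nu|^2\Gamma\,,\\
\big|\tfrac s2Zz\,\gamma^2\rho^2\,\nu\cdot p\big|&\le0.004\,|p|^2+0.015\,\gamma^2|\nu|^2\Gamma
\end{align*}
and
\begin{align*}
\big|sZz\,\gamma\rho^3(\Sigma_1(\nu,n_2)+\Sigma_2(\nu,n_1))\big|
&\le\tfrac18Z\rho^2\big((1+h)|\Sigma_1|^2+(1-h)|\Sigma_2|^2\big)+\frac{2z^2}{s^2}|\nu|^4\Gamma\\
&\le0.9\,\rho^2\sum_iw_i|\Sigma_i|^2+0.006\,|\nu|^4\Gamma\,.
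\end{align*}
Here $0.035\,\gamma^2|\nu|^2+0.006\,|\nu|^4\le0.011$. By (b) and \eqref{eq:E},
$$
\big|Q^\sharp\rho(\rho-1)\mathcal E\big|\le0.022\,\big(Z|\xi|^2+\Gamma\big)+0.0341\,\rho^2(\rho-1)^2\,.
$$
Together with (a) and (c), these bounds show that the whole integrand is at least
\begin{align*}
&\big(\bar\Phi-\tfrac1{60}-0.068\big)|p|^2-\big(\tfrac1{60}+0.0341\big)\rho^2(\rho-1)^2\\
&\qquad+0.06\,Z|\xi|^2+0.007\,\Gamma+0.1\,\rho^2\sum_iw_i|\Sigma_i|^2\,.
\end{align*}
Since $\bar\Phi\ge0.855$, we have $\frac1{60}+0.068\le0.1\,\bar\Phi$ and $\frac1{60}+0.0341\le0.06\,\bar\Phi$. This proves \eqref{eq:key}.

By \eqref{eq:id3}, $2\bar\Phi\epsilon=-\av{\mu^\sharp\rho\,\mathcal E}$. The Schwarz inequality, (b), \eqref{eq:E} and $\av{\rho^2}\le m^2$ give
$$
\bar\Phi\epsilon^2\le\frac{0.067}{4\bar\Phi}\,m^2\av{Z|\xi|^2+\Gamma}\le\frac{m^2}{50}\av{Z|\xi|^2+\Gamma}.
$$
If $\epsilon\le0$, the term $\Gamma$ can be omitted, because $\mu^\sharp\ge0$ and $\mathcal E\le|\xi|$. This yields the two lower bounds on $\mathcal R$.
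\end{proof}

\section{Bounds on the weights}\label{sec:weights}

In this section we derive Lemma \ref{bounds} from \eqref{eq:box}. The assertions are invariant under $h\mapsto-h$ combined with the exchange of the indices and $\xi\mapsto-\xi$. We therefore assume $0\le h<1$, and we recall that $t=h^2$.

\subsection{Proof of (a)}

By \eqref{eq:Zmu} and \eqref{eq:box}, $Z$ is decreasing and $Z\le e^{-0.3t}$. Since $e^{0.3t}\ge1+0.3\,t+0.045\,t^2$, this gives $ZD\le\frac23$ and $ZE\le0.1$. With $v:=y/Z$, it follows that
\begin{equation}\label{eq:basic}
\begin{gathered}
1-\tfrac t3\le Z\le1\,,\qquad0.68\le\tfrac32Z(D+E)\le1.15\,,\\
0.07\,h\le y\le0.1\,h\,,\qquad0.08\,h\le v\le0.15\,h\,.
\end{gathered}
\end{equation}
Hence $\bar\Phi=\int_0^1(Z-hy)\,dh\ge\frac89-\frac1{30}>0.855$ and $\bar\Phi-\Phi\le\int_0^1(1-h)y\,dh\le\frac1{60}$. The function $\mu$ is decreasing, with $\mu(0)-\bar\mu\le1.15/6$ and $\bar\mu-\mu(1)\le1.15/3$. As $\bar\mu\ge1.71$ and $\mu(1)=2Z(1)\ge\frac43$, the bounds on $\mu$ follow.

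We define $\eta_i$ and $\lambda_i$ by
\begin{align*}
4w_1&=(1+h)Z\eta_1\,,&\eta_1&=1+v-(1+h)\lambda_1\,,\\
4w_2&=(1-h)Z\eta_2\,,&\eta_2&=1-v-(1-h)\lambda_2\,.
\end{align*}
Since $Z\eta_i$ is an average of $Z\pm y\ge\frac23-0.1$, we have $\eta_i\ge0.56$. This is the asserted lower bound on $w_i$. From $4w_1=\Phi+\int_0^hZ$ and $0.83\le\Phi\le\Phi(1)=\bar Z\le0.91$ we get
\begin{equation}\label{eq:eta1}
0.83\le Z\eta_1\le0.96\,.
\end{equation}

Next, we show that
\begin{equation}\label{eq:lambda}
\lambda_2\ge l:=0.125+0.17\,h\,,\qquad Z\lambda_1\ge0.125-0.21\,h\,.
\end{equation}
The definitions give
$$
-\frac d{dh}\big((1-h)^2Z\lambda_2\big)=(1-h)Z(E+hD)\,,\qquad\frac d{dh}\big((1+h)^2Z\lambda_1\big)=(1+h)Z(E-hD)\,,
$$
and $(1-h)^2Z\lambda_2$ vanishes at $h=1$. In particular, $\lambda_2$ is bounded. Since $(1-h)l\le0.15$ and $0.51\le0.85\,D$,
$$
-\frac d{dh}\big((1-h)^2Zl\big)=(1-h)Z\big(0.08+0.51\,h+(1-h)l\,hD\big)\le(1-h)Z(E+hD)\,,
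$$
which proves the first bound. For the second one we use $\lambda_1(0)=\lambda_2(0)$, $(1+h)ZE\ge0.08(1+\frac h3)$ and $ZD\le\frac23$ to find
$$
(1+h)^2Z\lambda_1\ge0.125+0.08\,h-0.32\,h^2-\tfrac29h^3\ge(1+h)^2(0.125-0.21\,h)\,.
$$

By \eqref{eq:DE}, $a_1=2r_1\tan\tau$ and $a_2=2r_2\cot\tau$, where
$$
r_1:=1-\tfrac{1+h}2(E+hD)>0\,,\qquad r_2:=1+\tfrac{1-h}2(hD-E)\,.
$$
Thus $W_1=(1-2r_1)\tan\tau$, $W_2=(2r_2-1)\cot\tau$, $\beta_1=-\frac s2Zk_1$ and $\beta_2=\frac s2Zk_2$, with
\begin{equation}\label{eq:k}
\begin{split}
k_1&:=1+v+\eta_1(1-2r_1)\,,\\
k_2&:=1-v-\eta_2(2r_2-1)=(1-h)\big(\lambda_2-\eta_2(hD-E)\big)\,.
\end{split}
\end{equation}
Hence $(w_i/U_i^2)'=\beta_i/U_i^2$ is bounded, which completes the proof of (a).

\subsection{Proof of (b)}

Let $F$ be even with $\bar F=0$ and $\dot F=-hc(h)$, where $0\le c_-\le c\le c_+$. Then $F(h)=\int_0^1(\mathbf 1_{\{\zeta>h\}}-\zeta)\,\zeta c(\zeta)\,d\zeta$, and therefore
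$$
F^\sharp=\Big(\frac{1+t}{s^2}+tD\Big)\int_h^1(1-\zeta)\zeta c\,d\zeta+\Big(h(1-h)D-\frac{1-h}{1+h}\Big)\int_0^h\zeta^2c\,d\zeta\,.
$$
We estimate the positive terms and the negative term separately. With $j:=2h^3/(1+h)^2\le t/2$ we obtain
$$
\tfrac16s^2\big((1+j)c_--jc_+\big)\le F^\sharp\le\tfrac16s^2(1+j+tD)\,c_+\,.
$$
So $F^\sharp\ge0$ if $c_+\le3c_-$, and in any case $|F^\sharp|\le\frac16s^2(1+\frac{11}8t)c_+$. The function $1.8(1-\frac t3)-(1-t)(1+\frac{11}8t)^2$ is convex on $[0,1]$, and its tangent at $t=\frac12$ is positive there. Hence
$$
(F^\sharp)^2\le\tfrac1{20}\,c_+^2\,s^2Z\,.
$$
For $F=\mu-\bar\mu$ we can take $c_-=0.68$ and $c_+=1.15$ by \eqref{eq:basic}. For $F=-Q$ we have $c=\frac12Z(D+E)-2y/h\in[0,0.244]$. This proves (b).

\subsection{Proof of (c)}

Let $P_i$ be the orthogonal projection onto $n_i^\perp$. Since $M=-2sy-\beta_1-\beta_2$, we can write
$$
\mathcal Q(p,\xi)=N|\xi|^2+\sum_i\beta_iW_i(n_i\cdot\xi)^2+\tfrac s2Z\,p\cdot K\xi\,,\qquad K:=-4v+k_1P_1-k_2P_2\,.
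$$
We shall show that
\begin{equation}\label{eq:four}
N\ge0.833\,Z\,,\quad\beta_2W_2\ge-0.056\,Z\,,\quad\beta_1W_1\ge-0.08\,Z\,,\quad s\sqrt Z\,\|K\|\le\tfrac34\,.
\end{equation}
This implies (c), because $\frac38\sqrt Z|p||\xi|\le0.55\,Z|\xi|^2+0.064\,|p|^2$.

By \eqref{eq:N}, \eqref{eq:box} and \eqref{eq:basic},
$$
1-N/Z=s^2E+vh(1+s^2D)\le0.09+0.22625\,t-0.16625\,t^2\le0.167\,,
$$
which is the first bound. By \eqref{eq:k}, \eqref{eq:lambda} and $0<\eta_2\le1$, either $k_2\ge0$ or
$$
-k_2\le(1-h)(0.497\,h-0.205)+\tfrac5{24}(1-h)h^7\le0.043+0.011\,.
$$
Moreover, $0.91\le2r_2-1\le1+\frac78h(1-h)$. Together with $\eta_2\ge0.56$ this gives
\begin{equation}\label{eq:k2}
-0.054\le k_2\le0.5-v\,.
\end{equation}
Since $\beta_2W_2=\frac{1+h}2(2r_2-1)Zk_2$ and $0\le\frac{1+h}2(2r_2-1)\le1.03$, the second bound follows.

Let $\ell:=1-2r_1=(1+h)(E+hD)-1$, so that $k_1=1+v+\eta_1\ell$. We have $\ell\ge-0.92+0.68\,h$. If $\ell<0$, then $Zk_1\ge1-\frac t3+\ell>0$ by \eqref{eq:eta1}. So $k_1>0$ in all cases. The upper bound on $\ell$ provided by \eqref{eq:box} is convex in $h$, equals $-0.91$ at $h=0$ and $1$ at $h=1$, and is negative at $h=\frac{11}{16}$. Therefore
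\begin{equation}\label{eq:ell}
\ell\le0.91\,(\tfrac{16}{11}h-1)\quad\text{for }h\le\tfrac{11}{16}\,,\qquad\ell\le3.2\,h-2.2\quad\text{for }h\ge\tfrac{11}{16}\,.
\end{equation}
Now $\beta_1W_1=-\frac{1-h}2Zk_1\ell$ is nonnegative if $\ell\le0$. If $\ell>0$, then \eqref{eq:ell} and \eqref{eq:eta1} give
$$
\tfrac{1-h}2\,k_1\ell\le\frac{\ell(1-\ell)(1.15+1.44\,\ell)}{6.4}\le\frac{\frac14\cdot1.15+\frac4{27}\cdot1.44}{6.4}<0.08\,.
$$
This is the third bound.

Finally, $k_1>0$ and \eqref{eq:k2} imply, in the sense of quadratic forms,
$$
-(0.5+3v)\le K\le1.054-3v+\eta_1\ell\,.
$$
For the left side we note that $s(0.5+0.45\,h)\le\frac34$, since $sh\le\frac12$. For the right side we use $v\ge0.08\,h$, $0.83\le\sqrt Z\eta_1\le1.18$ and \eqref{eq:ell}. If $h\le\frac{11}{16}$, we get $s\sqrt ZK\le s(0.3+0.9\,h)\le\frac34$. If $h\ge\frac{11}{16}$, then $\sqrt Z\le1-0.139\,t$ gives $\sqrt Z(1.054-0.24\,h)\le1.054-0.316\,h$. Since $3s+4h\le5$, we conclude that
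$$
s\sqrt ZK\le\tfrac13(5-4h)(3.46\,h-1.54)\le\frac{11.14^2}{48\cdot3.46}<\frac34\,.
$$
This proves \eqref{eq:four}.

\subsection{Proof of (d)}

Inserting the expressions for $w_i'$, $w_i$, $W_i$ and $a_i$ into the definition of $G$, we obtain
$$
\frac GZ=\frac{1-h}2\big((1+v)(2r_1-1)-\eta_1r_1^2\big)+\frac{1+h}2\big((1-v)(2r_2-1)-\eta_2r_2^2\big)\,.
$$
Equivalently, $G=s^2Z\,(T_1+T_2-T_3)$, where $T_i:=\frac12\lambda_ir_i^2$ for $i=1,2$ and
$$
T_3:=\tfrac14\big((1+vh)(E^2+tD^2)+2(h+v)hDE\big)\,.
$$
If we insert the upper bounds on $v$, $D$ and $E$ into $T_3$, we get a polynomial in $t$ with nonnegative coefficients. Their sum is $0.2875$, and those of $1,t,t^2,t^3$ are at most $0.0021$, $0.1475$, $0.03063$ and $0.00005$, respectively. Since $t^3\le t^2\le\frac23t+\frac13t^4$, it follows that
\begin{equation}\label{eq:T3}
T_3\le0.0021+0.168\,t+0.118\,t^4\,.
\end{equation}

We claim that
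\begin{equation}\label{eq:T12}
T_1+T_2\ge0.11+0.009\,t\,.
\end{equation}
From \eqref{eq:lambda} and $r_2^2\ge2r_2-1\ge1+(1-h)(0.565\,h-0.09)$ we get
$$
T_2\ge g(h):=\tfrac12(0.125+0.17\,h)(0.91+0.655\,h-0.565\,h^2)\,.
$$
Let $h_0:=\frac{25}{42}$, which is the zero of $0.125-0.21\,h$. For $h\le h_0$ we have $E+hD\le0.09+0.7\,h$, and $r_1^2\ge2r_1-1$ gives
$$
T_1\ge\tfrac12(0.125-0.21\,h)(0.91-0.79\,h-0.7\,h^2)\,.
$$
Thus $T_1+T_2\ge0.11375-0.0267\,h+0.0595\,h^2$. This implies \eqref{eq:T12}, because $0.00375-0.0267\,h+0.0505\,h^2$ has negative discriminant. For $h\ge h_0$ we have $0<r_1\le\frac23$ and $Z\ge\frac23$, so $T_1\ge-0.07\,(h-h_0)$. The function $g(h)-0.07\,(h-h_0)-0.009\,h^2$ is concave on $[h_0,1]$ and exceeds $0.11$ at both endpoints. This proves \eqref{eq:T12}.

Since $\dot z=0.067-0.162\,t-0.117\,t^4$, the bounds \eqref{eq:T3} and \eqref{eq:T12} give $G\ge s^2Z(0.04+\dot z)$. Next, $\delta\ge2h$ and $z=hs^2\big(0.054+0.013\,(1+t+t^2+t^3)\big)$, so
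$$
s^{-2}\delta z+\dot z\ge0.067-0.028\,t+0.026\,(t^2+t^3)-0.091\,t^4\ge0.067-0.028\,t-0.039\,t^4\ge0\,.
$$
The same formula gives $0\le z\le0.106\,hs^2\le0.053\,s$. From $h-h^3\le0.385$ and $h-h^9\le0.68$ we get $z\le0.03$. Lastly, $\dot z\le0.067$ and $-s\dot z\le s(0.212-0.279\,s^2)\le0.072$. The proof of Lemma \ref{bounds} is complete.\qed

\section{An improved Gagliardo--Nirenberg inequality}\label{sec:gn}

This section is independent of the previous ones. We prove the following inequality, in which the point is that the coefficient $1.18$ is larger than one.

\begin{proposition}\label{improved}
Let $0\le f\in H^1(\Sph^3)$ with $\av{f^3}=1$ and $\av{xf^3}=0$, where $x\in\R^4$ is the position vector. Then for all $0\le r\le0.23$,
$$
\av{|\nabla f|^2}\ge(1.18+r)\av{f^4-f^2}-3.5\,r^2\,.
$$
\end{proposition}

We obtain it by averaging an inequality on hemispheres. For $a\in\Sph^3$ let $H_a:=\{x\in\Sph^3:\ x\cdot a>0\}$ and
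$$
[g]_a:=\frac3{4\pi}\int_{H_a}(x\cdot a)\,g\,,\qquad v_a(f):=\frac1{\pi^2}\int_{H_a}f^3\,.
$$
The means of these quantities with respect to $a$ are $\av g$ and $\av{f^3}$. The next lemma is really a statement about hyperbolic space. For related inequalities there, also obtained by rearrangement, see \cite{BFL,Ng}.

\begin{lemma}\label{hemisphere}
Let $0\le f\in H^1(\Sph^3)$ and assume that $v_a(f)=\frac4\pi\int_0^\theta\sin^2\zeta\,d\zeta$ with $0\le\theta<\pi$. Then
$$
\big[|\nabla f|^2+2f^2-f^4\big]_a\ge\sin^2\theta\,.
$$
\end{lemma}

\begin{proof}
There are logarithmic cut-off functions $\chi_k\to1$, compactly supported in $H_a$, with $[|\nabla\chi_k|^2]_a\to0$. We may therefore assume that $f\not\equiv0$ is Lipschitz and compactly supported in $H_a$. Multiplying the metric by $(x\cdot a)^{-2}$ turns $H_a$ into $\Hyp^3$. For $g:=(x\cdot a)f$ we have $\int_{\Hyp^3}g^3=\pi^2v_a(f)$ and, after an integration by parts,
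$$
\int_{\Hyp^3}\big(|\nabla g|^2-g^2-g^4\big)=\frac{4\pi}3\big[|\nabla f|^2+2f^2-f^4\big]_a\,.
$$
By the P\'olya--Szeg\H o inequality in $\Hyp^3$ \cite{Ba}, we may replace $g$ by its symmetric decreasing rearrangement, which we write as $\phi(r)/\sinh r$. The left side then equals $4\pi\int_0^\infty(\phi_r^2-\phi^4/\sinh^2r)\,dr$, where $\phi_r=d\phi/dr$. Define $\vartheta(r)\in(0,\theta]$ and $\mathcal S(r)$ by
$$
\int_0^{\vartheta(r)}\sin^2\zeta\,d\zeta=\int_0^r\frac{\phi(\zeta)^3}{\sinh\zeta}\,d\zeta\,,\qquad
\mathcal S:=\frac{2\phi^3\cot\vartheta}{3\sinh r}+\frac13\coth r\,\sin^2\vartheta\,.
$$
Differentiation gives
$$
\phi_r^2-\frac{\phi^4}{\sinh^2r}-\frac{d\mathcal S}{dr}
=\Big(\phi_r-\frac{\phi^2\cot\vartheta}{\sinh r}\Big)^2+\frac1{\sinh^2r}\Big(\frac{2\phi^6}{3\sin^4\vartheta}+\frac{\sin^2\vartheta}3-\frac{\phi^4}{\sin^2\vartheta}\Big),
$$
which is nonnegative by the inequality between the arithmetic and geometric means. As $r\to0$, both $\phi$ and $\vartheta$ are asymptotic to a positive multiple of $r$, so $\mathcal S\to0$. As $r\to\infty$, $\mathcal S\to\frac13\sin^2\theta$. The lemma follows by integration.
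\end{proof}

If $\av{f^3}<1$, then $v_a(f)<2$ for all $a$ and the lemma applies on every hemisphere. Averaging over $a$ and using homogeneity, we see that
\begin{equation}\label{eq:gnplain}
\av{g^4}\le\av{g^3}^{2/3}\av{|\nabla g|^2+2g^2}\qquad\text{for all }0\le g\in H^1(\Sph^3)\,.
\end{equation}

\begin{proof}[Proof of Proposition \ref{improved}]
We abbreviate $\mathcal T:=\av{|\nabla f|^2}$, $\mathcal P:=\av{f^4-f^2}$ and $\mathcal N:=1-\av{f^2}$. By H\"older's inequality, $0\le\mathcal N\le\mathcal P$. We first show that
\begin{equation}\label{eq:averaged}
\mathcal T\ge(1+q)\mathcal P+(1-q)\mathcal N-\tfrac54q^2\qquad\text{for all }0\le q\le0.58\,.
\end{equation}
Let $\omega:=(1+q)^{3/2}\in[1,2)$ and write $\omega=\frac4\pi\int_0^\theta\sin^2\zeta\,d\zeta$. Then
$$
\omega-1=\frac4\pi\int_0^{|\cos\theta|}\sqrt{1-\zeta^2}\,d\zeta\ge|\cos\theta|\,,
$$
so $\sin^2\theta\ge\omega(2-\omega)$. We put $v_a:=v_a(f)$ and apply Lemma \ref{hemisphere} to $(\omega/v_a)^{1/3}f$. This gives
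$$
v_a^{2/3}\big[|\nabla f|^2+2f^2\big]_a\ge(1+q)\big[f^4\big]_a+\big(2\sqrt{1+q}-(1+q)^2\big)\,v_a^{4/3}\,,
$$
which also holds if $v_a=0$. We bound $v_a^{2/3}\le1+\frac23(v_a-1)$ and average over $a$. The function $v_a-1=\av{\operatorname{sgn}(x\cdot a)f^3}$ is odd in $a$. Hence for each fixed $x'\in\Sph^3$,
$$
\int_{\Sph^3}(v_a-1)(x'\cdot a)_+\,da=\frac12\int_{\Sph^3}(v_a-1)\,x'\cdot a\,da=\text{const}\ x'\cdot\av{xf^3}=0\,.
$$
On the right side the coefficient of $v_a^{4/3}$ is positive, and the mean of $v_a^{4/3}$ is at least one. Thus
$$
\mathcal T+2\av{f^2}\ge(1+q)\av{f^4}+2\sqrt{1+q}-(1+q)^2\,,
$$
and \eqref{eq:averaged} follows from $2\sqrt{1+q}\ge2+q-\frac14q^2$.

Next, we bound $\mathcal N$ from below. We may assume that $\mathcal T\le1.41\,\mathcal P$, for otherwise there is nothing to prove. With $g:=f-1\ge-1$, the constraint $\av{f^3}=1$ gives
$$
\mathcal N=\av{g^2+\tfrac23g^3}\,,\qquad\mathcal P=\av{3g^2+\tfrac{10}3g^3+g^4}\ge\big(2\sqrt3+\tfrac{10}3\big)\av{g_+^3}.
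$$
By \eqref{eq:gnplain} and $\av{g_+^3}\le1$,
$$
\mathcal P-5\mathcal N=\av{g^4-2g^2}\le\av{g_+^4-2g_+^2}\le\av{g_+^3}^{2/3}\mathcal T\le0.28\,\mathcal P^{2/3}\mathcal T\,.
$$
Therefore, using once more the inequality between the means,
$$
\mathcal N\ge0.2\,\mathcal P-0.079\,\mathcal P^{5/3}\ge0.18\,\mathcal P-0.061\,\mathcal P^2\,.
$$

If $\mathcal P\le1.74$, we insert this into \eqref{eq:averaged} with $q=\mathcal P/3$ and find
$$
\mathcal T\ge1.18\,\mathcal P+\big(\tfrac{0.82}3-\tfrac5{36}-0.061\big)\mathcal P^2\ge1.18\,\mathcal P+\tfrac1{14}\mathcal P^2\ge(1.18+r)\mathcal P-3.5\,r^2\,.
$$
If $\mathcal P\ge1.74$, we use \eqref{eq:averaged} with $q=\frac12$ and $\mathcal N\ge0$. Then
$$
\mathcal T-(1.18+r)\mathcal P+3.5\,r^2\ge1.74\,(0.32-r)-\tfrac5{16}+3.5\,r^2\,,
$$
and the right side is positive since its discriminant is negative.
\end{proof}

\section{Completion of the proof}

We can now prove Theorem \ref{leastenergy}. The two integrals in the theorem agree by Lemma \ref{firstorder}, and the conformal images of $(U_1e_1,U_2e_2)$ give equality. It remains to show that a nontrivial solution with $\int|A_1|^3\le I_*$ is such an image. By \eqref{eq:energy}, this assumption means that
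\begin{equation}\label{eq:assumption}
\epsilon\le1-m^3\,.
\end{equation}
Lemma \ref{bounds}\,(a) gives $\epsilon\le0.12\,m^3$ and $m^3\le1.29\,(m^3+\epsilon)\le1.29$. In particular, $m\le1.09$.

Since $\rho$ is a homogeneous function of degree one of $(u_1,u_2)$, the density $\rho^3$ transforms as a measure when the solution is pulled back by a conformal map. By Hersch's lemma \cite{He}, every nonzero finite measure without atoms on a sphere has an image under an orientation preserving conformal map whose center of mass is the origin. So we may assume that $\av{x\rho^3}=0$.

Let $\mathcal T$, $\mathcal P$ and $\mathcal N$ be the quantities of the previous section for $f:=\rho/m$. Then
\begin{align*}
\av{\rho^4-\rho^2}&=m^4\mathcal P+m^2(m^2-1)(1-\mathcal N)\,,\\
\av{\rho^2(\rho-1)^2}&\le m^4\mathcal P+m^2(m-1)^2\,.
\end{align*}
We divide \eqref{eq:key} by $m^2$ and use $0\le\mathcal N\le\mathcal P$. With $w:=\epsilon/m^2$ we arrive at
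\begin{equation}\label{eq:final}
0.9\,\mathcal T+m^{-2}\mathcal R\le1.06\max\{1,m^2\}\,\mathcal P+B(w)\,,
\end{equation}
where $B(w):=m^2-1+0.06\,(m-1)^2+\frac23w$. By \eqref{eq:assumption} we have $w\le w_0:=(1-m^3)/m^2$, and we note that
\begin{equation}\label{eq:Bw0}
B(w_0)=(m-1)^2\Big(\frac{3m^2+4m+2}{3m^2}+0.06\Big).
\end{equation}

Suppose that $m>1$. We apply Proposition \ref{improved} with $r=1.18\,(m^2-1)\le0.23$ and get
$$
0.9\,\mathcal T\ge1.06\,m^2\mathcal P-19.2\,(m-1)^2\,.
$$
Since $w\le w_0<0$, Proposition \ref{key} gives
$$
m^{-2}\mathcal R\ge3w_0^2=3(m-1)^2(1+m^{-1}+m^{-2})^2\ge22.6\,(m-1)^2\,.
$$
On the other hand, $B(w)\le3.06\,(m-1)^2$ by \eqref{eq:Bw0}. These three bounds contradict \eqref{eq:final}.

Hence $m\le1$. Proposition \ref{improved} with $r=0$ gives $0.9\,\mathcal T\ge1.062\,\mathcal P$, so \eqref{eq:final} and Proposition \ref{key} imply
\begin{equation}\label{eq:last}
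0.35\,w^2\le0.002\,\mathcal P+m^{-2}\mathcal R\le B(w)\,.
\end{equation}
If $m\le0.9$, then $w\le0.12$ gives $B(w)<0$, which is impossible. If $0.9<m<1$, then $3(1-m)/m\le w_0\le0.34$. Since $B(w)-0.35\,w^2$ is increasing for $w\le0.34$, we get from \eqref{eq:Bw0}
$$
B(w)-0.35\,w^2\le B(w_0)-0.35\,w_0^2\le(3.06-3.15)\,\frac{(1-m)^2}{m^2}<0\,,
$$
which is impossible as well. Thus $m=1$. Then $B(w)\le0$, and \eqref{eq:last} and \eqref{eq:final} give $\mathcal P=\mathcal R=\mathcal T=0$. In other words,
$$
\rho=1\,,\qquad\nabla\tau=\nu\,,\qquad\gamma=0\,,\qquad\Sigma_1=\Sigma_2=0\qquad\text{almost everywhere}\,.
$$

It remains to identify the solution. The frame $(n_1,n_2,\nu)$ is orthonormal, and $n_1\cdot\nabla u_1=0$. By the discussion following \eqref{eq:frame}, the restriction of $\nabla n_1$ to $n_1^\perp$ vanishes, and \eqref{eq:frame} gives $\nabla_{n_1}n_1=(W_1+a_1)\nu=\tan\tau\,\nu$. The field $X:=\cos\tau\,n_1=(\cos\tau/U_1)A_1$ belongs to $H^1$ and satisfies
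$$
\nabla_{n_1}X=\sin\tau\,\nu\,,\qquad\nabla_\nu X=-\sin\tau\,n_1\,,\qquad\nabla_{n_2}X=0\,.
$$
So $X$ is a Killing field, and $\nabla\wedge X=2\sin\tau\,n_2$. After a rotation, $X=c_1\partial_{\theta_1}+c_2\partial_{\theta_2}$ with $c_1\ge|c_2|$, and then $\nabla\wedge X=2c_1\partial_{\theta_2}+2c_2\partial_{\theta_1}$. The relations $X\cdot(\nabla\wedge X)=0$ and $|X|^2+\frac14|\nabla\wedge X|^2=1$ become $c_1c_2=0$ and $c_1^2+c_2^2=1$. Therefore
$$
\cos\tau\,n_1=\partial_{\theta_1}\,,\qquad\sin\tau\,n_2=\partial_{\theta_2}\,.
$$
This shows that $\tau$ is the coordinate from the introduction and that $A_i=U_i(\tau)\,e_i$. Theorem \ref{leastenergy} is proved, and with it Theorem \ref{main} and Corollary \ref{linking}.\qed

\end{document}
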